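\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{prb}[thm]{Problem}

\newcommand{\fin}{\hfill\ensuremath{\diamond}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\fraka}{\mathfrak{a}}
\newcommand{\frakb}{\mathfrak{b}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakn}{\mathfrak{n}}
\newcommand{\frakp}{\mathfrak{p}}
\DeclareMathOperator{\ara}{ara}
\DeclareMathOperator{\afr}{afr}
\DeclareMathOperator{\cd}{cd}
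\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Var}{Var}
\numberwithin{equation}{subsection}

\begin{document}
\title{On arithmetic rank in small codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an algebraic set in affine $n$-space whose components have
codimension at most $c$ is the zero set of $n+1-\lfloor (n-1)/c\rfloor$
polynomials, and that $2c$ polynomials suffice for the cone over a smooth
projective variety of codimension $c$. These numbers exceed the sharp local
cohomology bounds of Faltings and of Barth--Ogus by one. The proofs rest on
an invariant that is within one of the arithmetic rank, is local, and does
not change under finite covers.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\begin{ntn}
Rings are commutative and, unless we say otherwise, Noetherian. The letter
$\KK$ denotes a field of any characteristic. We fix a ring $R$ and an ideal
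\[
I=(b_1,\ldots,b_\nu)\subseteq R,
\]
and for every $R$-algebra $A$ we put
\[
U_A=\Spec(A)\smallsetminus\Var(IA).
\]
The \emph{arithmetic rank} $\ara(I,A)$ is the least number of elements that
generate $IA$ up to radical. The \emph{cohomological dimension} $\cd(I,A)$ is
the least $r\geq0$ such that $H^i_I(-)$ vanishes on $A$-modules for all $i>r$.
We omit $A$ from the notation if $A=R$. The empty scheme counts as
affine.\fin
\end{ntn}

One of the oldest uses of local cohomology is the inequality
$\cd(I)\le\ara(I)$. If a variety has few equations then its high local
cohomology modules vanish, and with them whole columns of the Lyubeznik and
\v Cech--de Rham tables studied by Reichelt, Walther and Zhang in \cite{RWZ}.
The main vanishing theorems of the subject, however, make no assumption on the
number of equations. Suppose that $R$ is a regular local ring of dimension $n$
containing a field, and that the minimal primes of $I$ have height at most
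$c$. Faltings \cite{Faltings} proved that
\[
\cd(I)\le n-\left\lfloor\frac{n-1}{c}\right\rfloor .
\]
This bound is sharp \cite{L-examples}. It was refined in \cite{HL}, and it has
an \'etale counterpart \cite{L-etale}. If $I$ defines the cone over a smooth
projective variety in characteristic zero, then Barth's theorem \cite{Barth},
in the form given to it by Ogus \cite{Ogus}, says that $\cd(I)\le 2c-1$,
whatever the dimension.

The general upper bounds for the number of equations have been far weaker.
Kronecker's $n+1$ equations for a subset of affine $n$-space were reduced to
$n$ by Storch \cite{Storch} and by Eisenbud and Evans \cite{EE}. In positive
characteristic, or for local complete intersections, one can reach $n-1$ if
there are no isolated points; see \cite{CN,L-equations}. These bounds do not
improve when the codimension is small. We refer to \cite{WZ} for a survey, and
to \cite{BPW,TV} for recent work on special families.

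In this article we show that both vanishing theorems are accounted for by
equations, at the cost of a single additional one.

\begin{thm}\label{thm-faltings}
Let $R$ be an excellent regular ring of finite dimension $n\geq1$ that
contains a field, for example $\KK[x_1,\ldots,x_n]$ or
$\KK[[x_1,\ldots,x_n]]$. Let $c\geq1$, and suppose that all minimal primes of
$I$ have height at most $c$. Then
\[
\ara(I)\le n+1-\left\lfloor\frac{n-1}{c}\right\rfloor .
\]
\end{thm}

\begin{thm}\label{thm-barth}
In the situation of Theorem \ref{thm-faltings}, let $s\geq0$ and suppose that
$\ara(I,R_\frakp)\le c$ for all $\frakp$ outside a closed set of dimension at
most $s$. Then
\[
\ara(I)\le 2c+s-\left\lceil\frac{s}{c}\right\rceil .
\]
In particular, the ideal of a projective variety of codimension $c$ that is
smooth, or has only isolated singularities, is generated up to radical by
$2c$ polynomials.
\end{thm}

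The bound in Theorem \ref{thm-faltings} and the bound $2c$ are within one of
the best possible (Example \ref{exa-sharp}). Hartshorne's conjecture
\cite{H-small} predicts that a smooth projective variety of codimension $c$
and dimension greater than $2c$ is a complete intersection. Theorem
\ref{thm-barth} gives unconditionally a number of equations that depends on
$c$ alone. We stress that our equations are in general not homogeneous, even
if $I$ is.

\bigskip

Vanishing theorems are proved by localizing, by passing to finite covers, and
by cutting with hypersurfaces. Arithmetic rank can drop under the first two
operations, and an induction that uses them repeatedly cannot afford any loss.
We therefore work with the following substitute.

\begin{dfn}
A sequence $f_1,\ldots,f_k\in IA$ is \emph{good for $A$} if
$U_{A/(f_1,\ldots,f_k)}$ is affine. The \emph{affine rank} $\afr(I,A)$ is zero
if $U_A$ is empty. Otherwise it is $k+1$, where $k\geq 0$ is the least length
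of a good sequence for $A$.\fin
\end{dfn}

\begin{thm}\label{thm-afr}
For every ideal $I$ of a Noetherian ring $R$ the following hold.
\begin{enumerate}
\item $\cd(I)\le\afr(I)\le\ara(I)\le\afr(I)+1$.
\item If $R\to S$ is finite and surjective on spectra, then
$\afr(I,R)=\afr(I,S)$.
\item $\afr(I,R)=\max_\frakm\afr(I,R_\frakm)$, where $\frakm$ runs through the
maximal ideals.
\item $\afr(I,R)\le\max\{\afr(I,R_t),\ \afr(I,R/tR)+1\}$ for every $t\in R$.
\item If $R$ is local and excellent, then $\afr(I,R)=\afr(I,\hat R)$.
\end{enumerate}
\end{thm}

Hence any succession of finite covers, Zariski covers and (for excellent
rings) completions changes the arithmetic rank by at most one in total.

Section \ref{sec-afr} contains the proof of Theorem \ref{thm-afr}. Its core is
a division property of local cohomology, Lemma \ref{lem-division}. With it one
can make a good element vanish on any given closed affine subset of $U_R$, and
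then perturb it so that it becomes good for a second ring as well. In Section
\ref{sec-ara} we deduce Theorems \ref{thm-faltings} and \ref{thm-barth}.

Several ingredients have antecedents. The link between equations, surjective
multiplication maps on local cohomology, and large cyclic submodules is
developed by Hartshorne and Polini in \cite{HP}. A good sequence gives a
special kind of affine stratification in the sense of Roth and Vakil
\cite{RV}. Our localization argument follows the pattern of Quillen patching
\cite{Q-patching}. The cover in Lemma \ref{lem-cover} is a Galois version of a
construction in \cite{Q-K}, and the induction in Proposition \ref{prop-union}
is modeled on the one for cohomological dimension in \cite{Faltings,HL}.

\medskip
\quad{\bf Standard results used below.}

\begin{rmk}\label{rmk-facts}\leavevmode
\begin{enumerate}
\item (\cite[Ex.~II.2.17]{H-book}) The scheme $U_A$ is affine if and only if
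$I$ generates the unit ideal of $\Gamma(U_A,\calO)$.
\item (Chevalley, \cite[II.6.7.1]{EGA}) A separated Noetherian scheme with a
finite surjection from an affine scheme is affine. Thus affineness depends only
on the reduced structure, and a finite union of closed affine subsets of $U_A$
is affine.
\item (\cite[Thm.~124]{Kaplansky}) If the ideal $(g)+\fraka$ lies in none of
finitely many given primes, then some element of $g+\fraka$ lies in none of
them.
\item (\cite[Ch.~V, \S2.3]{Bourbaki}) Let $B$ be a normal domain and $\bar B$
its integral closure in a finite normal extension of its fraction field. Two
homomorphisms from $\bar B$ to a field that agree on $B$ differ by a
$B$-automorphism of $\bar B$.
\item (\cite{Popescu}) The completion of an excellent local ring $R$ is a
filtered colimit of smooth $R$-algebras.
\item (\cite[IV.17.16.3, IV.18.4.6]{EGA}) A smooth algebra with nonempty closed
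fiber over a local ring $R$ admits an $R$-algebra map to an algebra
$(R[T]/(q))_g$ with nonempty closed fiber, where $q,g\in R[T]$ and $q$ is
monic.
\item For monic $q\in R[T]$, adjoining roots one at a time gives a
\emph{splitting algebra}: a finite free $R$-algebra of positive rank over which
$q=\prod_i(T-y_i)$.\fin
\end{enumerate}
\end{rmk}

\section{Affine rank}\label{sec-afr}

\subsection{Basic properties}

If $A\to A'$ is a map of $R$-algebras then $U_{A'}\to U_A$ is an affine
morphism. So a good sequence for $A$ is good for $A'$, and
\begin{equation}\label{eqn-monotone}
\afr(I,A')\le\afr(I,A).
\end{equation}
Good sequences may be padded with zeros. Hence for $r\geq1$ the inequality
$\afr(I,A)\le r$ means that $A$ has a good sequence of length $r-1$.

Define a vector bundle $\calS_A$ on $U_A$ by the exact sequence
\[
0\to\calS_A\to\calO^{\nu}\xrightarrow{(b_1,\ldots,b_\nu)}\calO\to0 .
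\]
Put $H(A)=H^1(U_A,\calS_A)$, and let $\xi_A\in H(A)$ be the coboundary of $1$.
The pair $(H(A),\xi_A)$ is functorial in $A$, and commutes with localization
and with filtered colimits. Every element of $H(A)$ is killed by a power of
$I$, since $H(A)_{b_j}=0$ for all $j$. By Remark \ref{rmk-facts}(1),
\begin{equation}\label{eqn-xi}
U_A\text{ is affine}\iff\xi_A=0\iff H(A)=0 .
\end{equation}
We call $A$ \emph{thin} if $H^i(U_A,\calF)=0$ for all $i\geq2$ and all
quasi-coherent $\calF$. An algebra over a thin ring is thin.

\begin{lem}\label{lem-basic}
Let $A$ be an $R$-algebra.
\begin{enumerate}
\item Let $z\in A$ be such that $U_{A/zA}$ is affine. Then $zH(A)=H(A)$. If in
addition $A_z$ is thin, then $A$ is thin. In particular, $A$ is thin if it has a
good element.
\item Let $A$ be thin and $\fraka\subseteq A$ an ideal. Then $U_{A/\fraka}$ is
affine if and only if $\xi_A\in\fraka H(A)$.
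\item If $f$ is good for $A$, then there is $N\geq1$ such that all elements of
$f+I^NA$ are good for $A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The kernel and cokernel of $z$ on a quasi-coherent sheaf $\calF$ are
sheaves on the affine scheme $U_{A/zA}$, so they have no higher cohomology.
Hence $z$ is surjective on $H^1(U_A,\calF)$ and bijective on $H^i(U_A,\calF)$
for $i\geq2$. If $A_z$ is thin, the latter groups vanish after inverting $z$,
and so they are zero. If $z\in IA$ then $U_{A_z}=\Spec(A_z)$, so $A_z$ is thin.

(2) The functor $M\mapsto H^1(U_A,\calS_A\otimes\tilde M)$ is right exact.
Therefore $H(A/\fraka)=H(A)/\fraka H(A)$, and \eqref{eqn-xi} applies.

(3) By (1) and (2) we have $\xi_A=f\theta$ for some $\theta$. Choose $N$ with
$I^N\theta=0$ and use (2) again.
\end{proof}

\subsection{Affine complements}

\begin{prop}\label{prop-two}
If $U_R$ is affine then $\ara(I)\le2$.
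\end{prop}

We prepare the proof with some terminology. For an $R$-algebra $B$ write
$\bar I$ for the image of $I$ in $B$ (and not for the ideal it generates). We
consider algebras with the property
\begin{equation}\label{eqn-denominators}
\text{for each $\gamma\in B$ there is $N$ with }I^N\gamma\subseteq\bar I .
\end{equation}
This holds for $B=\Gamma(U_R,\calO)$, because the cokernel $H^1_I(R)$ of
$R\to B$ is $I$-torsion, and it passes to quotients of $B$.

Call $x\in B$ \emph{small} if for each $\gamma\in B$ one has
$x^N\gamma\in\bar I$ for all $N\gg0$. Elements of $\bar I$ are small, and $x$
is small if some power of $x$ is. A sum of small elements $x,y$ is small.
Indeed, given $\gamma$, choose $N_0$ such that $x^i$ and $y^i\gamma$ lie in
$\bar I$ for $i\geq N_0$. Then $x^iy^{N-i}\gamma\in\bar I$ if both exponents
are at least $N_0$. The remaining terms of $(x+y)^N\gamma$ are integer
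multiples of $y^{N-i}(x^i\gamma)$ or $x^{N-i}(y^i\gamma)$ with $i<N_0$, and
these lie in $\bar I$ for $N\gg0$.

\begin{lem}\label{lem-three-two}
Suppose that $B$ satisfies \eqref{eqn-denominators}. If three elements of
$\bar I$ generate the unit ideal of $B$, then so do two elements of $\bar I$.
\end{lem}

\begin{proof}
Write $a_1r_1+a_2r_2+a_3r_3=1$ with $a_i\in\bar I$ and $r_i\in B$.

\emph{Step 1.} We construct $v_1,v_2\in\bar I$ and $\alpha,\beta\in B$ with
\begin{equation}\label{eqn-step1}
(\alpha,\beta)=B,\qquad(\alpha,v_1,v_2)=B,\qquad
e:=\alpha v_1+\beta v_2\equiv1\pmod{a_3}.
\end{equation}
Put $d=a_1r_1$ and $d'=1-a_2r_2$, so that $d\equiv d'\pmod{a_3}$. Choose
$i\geq1$ with $da_1^i\in\bar I$, and then a positive power $\sigma$ of $a_2$
with $\sigma r_1^i\in\bar I$. Define
\begin{align*}
v_1&=da_1^i-\sigma, & v_2&=d^{\,i+1}-r_1^iv_1=\sigma r_1^i,\\
v'_1&=d'a_1^i-\sigma, & v'_2&=(d')^{i+1}-r_1^iv'_1 .
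\end{align*}
Then $v_1,v_2\in\bar I$, and $(v_1,v_2)\equiv(v'_1,v'_2)\pmod{a_3}$. A prime
containing $v'_1$ and $v'_2$ would contain $d'$ and $a_2$, which is impossible.
So $\alpha_0v'_1+\beta_0v'_2=1$ for some $\alpha_0,\beta_0\in B$. Put
\[
\alpha=\alpha_0+(1-\alpha_0)v'_2,\qquad\beta=\beta_0-(1-\alpha_0)v'_1 .
\]
Then $\alpha v'_1+\beta v'_2=1$, which gives the first and third conditions in
\eqref{eqn-step1}. Modulo a prime containing $v_1$ and $v_2$ we have $d=0$ and
$a_2=0$. Hence $d'=1$, $v'_1=a_1^i$ and $v'_2=1-d^{\,i}=1$, so that $\alpha=1$.
This gives the second condition.

\emph{Step 2.} Put $w=ev_2$. A prime containing $\alpha,v_1,w$ contains
$\beta v_2^2$ and does not contain $\beta$. It therefore contains $v_2$,
contrary to \eqref{eqn-step1}. Thus $(\alpha,v_1,w)=B$.

Choose an odd integer $j$ with $ev_1^j,ev_2^j\in\bar I$. The polynomial
$(X+Y)^j-X^j-Y^j$ is divisible by $Y(X+Y)$ in $\ZZ[X,Y]$, so
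\[
e^j-\beta^jv_2^j\equiv\alpha^jv_1^j\pmod w .
\]
The two factors on the right are comaximal modulo $w$, so this factorization
lifts: there are $h,k\in B$ with
\[
h\equiv\alpha^j,\quad k\equiv v_1^j\pmod w,\qquad
hk\equiv e^j-\beta^jv_2^j\pmod{w^{j+1}} .
\]
(If $hk$ exceeds its target by $w^m\gamma$ with $m\geq1$, and
$\lambda h+\mu k\equiv1\pmod w$, replace $h,k$ by $h-w^m\gamma\mu$ and
$k-w^m\gamma\lambda$. The error then lies in $(w^{m+1})$.) Since
$w^{j+1}=we^jv_2^j$, we obtain $l\in B$ with
\[
hk+lv_2^j=e^j,\qquad l\equiv\beta^j\pmod w .
\]

\emph{Step 3.} Write $k=v_1^j+w\kappa$. Let $\tau$ be a positive power of $a_3$
such that $\tau h$, $\tau l$ and $\tau he^{2j-1}\kappa^j$ lie in $\bar I$. Put
\[
F=ek-\tau l,\qquad G=ev_2^j+\tau h .
\]
Then $hF+lG=e^{j+1}$. A prime containing $F$ and $G$ thus contains $e$ and $w$,
and it does not contain $\tau$ because $e\equiv1\pmod{a_3}$. So it contains
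$h$ and $l$, and hence $\alpha$ and $\beta$, which is impossible. Therefore
$(F,G)=B$.

We have $G\in\bar I$. In $F=ev_1^j+e^2v_2\kappa-\tau l$ the outer terms lie in
$\bar I$, and
\[
(e^2v_2\kappa)^j=e^{2j-1}\kappa^j\cdot ev_2^j
\equiv-\tau he^{2j-1}\kappa^j\pmod G .
\]
Hence $F$ is small in $B/(G)$, and some power of $F$ is congruent modulo $G$ to
an element $F'\in\bar I$. Then $(F',G)=B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-two}]
Let $B=\Gamma(U_R,\calO)$, and let $a_1,\ldots,a_m\in I$ generate the unit ideal
of $B$, with $m$ minimal. If $m\geq3$, then Lemma \ref{lem-three-two} applied
to $B/(a_4,\ldots,a_m)$ contradicts minimality. So $m\le2$. The $a_i$ have no
common zero on $U_R$, so they generate $I$ up to radical.
\end{proof}

The shape of the pair $(F,G)$ was suggested by the two equations for the
maximal minors of a $2\times3$ matrix with a zero entry that appear in
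\cite{LSW}.

\begin{proof}[Proof of Theorem \ref{thm-afr}(1)]
We may assume that $U_R\neq\emptyset$. If $f_1,\ldots,f_r\in I$ generate $I$ up
to radical, then $U_{R/(f_1,\ldots,f_{r-1})}$ is the principal open set defined
by $f_r$. Hence $\afr(I)\le\ara(I)$.

Now let $f_1,\ldots,f_k$ be good for $R$. Proposition \ref{prop-two} for
$R/(f_1,\ldots,f_k)$ gives $\ara(I)\le k+2$. Moreover
$\cd(I,R/(f_1,\ldots,f_k))\le1$. For $f\in I$ one has
$\cd(I,A)\le\cd(I,A/fA)+1$, since in higher degrees $f$ acts injectively on the
$I$-torsion modules $H^i_I(M)$. So $\cd(I)\le k+1$.
\end{proof}

\subsection{Division}

The point of the next lemma is that $P$ does not depend on $N$.

\begin{lem}\label{lem-division}
Let $A$ be an $R$-algebra, and let $z\in R$ be such that $U_{A/zA}$ is affine.
Suppose that $\eta\in H(A)$ is killed by a power of $z$. Then there is
$P\geq1$ such that for every $N$ there are $\varepsilon\in I^N\subseteq R$ and
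$\theta\in H(A)$ with
\[
\varepsilon\theta=\eta,\qquad z^P\theta=0 .
\]
\end{lem}

\begin{proof}
Let $z^p\eta=0$ with $p\geq1$. For $m\geq1$ the scheme $U_{A/z^mA}$ is affine;
let $B_m$ be its ring of functions. We also write $A$ for the image of $A$ in
$B_m$. Then $B_m/A$ is $I$-torsion, and $B_m/zB_m=B_1$. Choose
$r_1,\ldots,r_\nu\in B_1$ with $\sum b_jr_j=1$, and $L\geq1$ with
$I^Lr_j\subseteq A$ for all $j$. Put
\[
e_j=p\,(2L\nu+2)^j\quad(0\le j\le\nu),\qquad P=p+4^\nu e_\nu .
\]

\emph{Step 1: reduction to functions.} Let $\calF$ be the quotient of $\calS_A$
by its $z$-power torsion. The torsion subsheaf has no higher cohomology, so
$H^1(U_A,\calF)=H(A)$. Let
\[
\delta_m\colon\Gamma(U_A,\calF/z^m\calF)\to H(A)
\]
be the connecting map for multiplication by $z^m$ on $\calF$. It is $A$-linear,
and its image is the kernel of $z^m$. Write $\eta=\delta_p(\sigma)$. By
affineness $\sigma$ lifts to a section $\tilde\sigma$ of $\calF/z^P\calF$, and
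then $\eta=\delta_P(z^{P-p}\tilde\sigma)$. Since $U_A$ is quasi-affine, $\calF$
is generated by finitely many global sections $\mu_i$. These are killed by
$\delta_P$, and $\tilde\sigma=\sum\beta_i\mu_i$ with $\beta_i\in B_P$. It is
enough to find $\varepsilon\in I^N$ such that
\begin{equation}\label{eqn-goal}
z^{P-p}\beta_i\in A+\varepsilon B_P\quad\text{for all }i .
\end{equation}
For if $z^{P-p}\beta_i\in A+\varepsilon\gamma_i$, then
$\theta=\delta_P(\sum\gamma_i\mu_i)$ has the required properties.

\emph{Step 2: a partition of unity.} Lift the $r_j$ to $B_P$. After dividing
the lifts by a unit that is congruent to $1$ modulo $z$, we may assume that
$\sum b_jr_j=1$ in $B_P$. For $a$ in a finite generating set of $I^L$, each
$ar_j$ is the sum of an element of $A$ and a nilpotent element. So the
$A$-subalgebra $A'\subseteq B_P$ generated by the $I^Lr_j$ is a finite
$A$-module. Let $D$ be a multiple of $e_\nu$ so large that
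\[
D\geq Ne_\nu\qquad\text{and}\qquad I^D\beta_iA'\subseteq A\ \text{ for all }i .
\]
Expanding $1=(\sum b_jr_j)^{\nu D}$ gives $1=\sum_jb_j^D\rho_j$, where each
$\rho_j$ is an $R$-linear combination of monomials of degree $\nu D$ in
$r_1,\ldots,r_\nu$. Thus $I^{L\nu D}\rho_j\subseteq A'$, and
\begin{equation}\label{eqn-poles}
I^{(L\nu+1)D}\rho_j\beta_i\subseteq A\quad\text{for all }i,j .
\end{equation}

\emph{Step 3: the element $\varepsilon$.} In $R$, put
\[
\varepsilon_j=z^{4^j}b_j^{D/e_j},\qquad
\varepsilon=\varepsilon_1+\cdots+\varepsilon_\nu\in I^N .
\]
The summands before $\varepsilon_j$ lie in $I^{D/e_{j-1}}$, and those after it
are divisible by $z^{4^{j+1}}$. So
$\varepsilon_j\in I^{D/e_{j-1}}+(z^{4^{j+1}})+(\varepsilon)$. Raise this to the
power $e_j$. Modulo $\varepsilon$, each resulting product contains at least
$e_j/2$ factors from one of the first two ideals. Hence
\[
z^{4^je_j}b_j^D\in I^{(L\nu+1)D}+(z^{2\cdot4^je_j})+(\varepsilon).
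\]
Multiply by $z^{P-p-4^je_j}$. Since $4^je_j\geq p$, we find
\[
z^{P-p}b_j^D\in I^{(L\nu+1)D}+(z^P)+(\varepsilon).
\]
Now multiply by $\rho_j\beta_i$ in $B_P$, where $z^P=0$, and sum over $j$. By
\eqref{eqn-poles} this gives \eqref{eqn-goal}.
\end{proof}

We draw two consequences. The first allows us to perturb, the second to
prescribe zeros.

\begin{cor}\label{cor-perturb}
Let $z\in I$ be good for $A$. There is $P\geq1$ with the following property.
For every $N\geq1$ there is $\varepsilon\in I^N$ such that $u+\varepsilon$ is
good for $A$ whenever $u\in I$ has image in $z^PA$.
\end{cor}

\begin{proof}
Apply Lemma \ref{lem-division} to $\eta=\xi_A$. Then
$(u+\varepsilon)\theta=\xi_A$.
\end{proof}

\begin{prop}\label{prop-zeros}
Suppose that some $z\in I$ is good for $A$. Let $\fraka\subseteq R$ be an ideal
such that $U_{A/\fraka A}$ is affine. Then $\fraka I$ contains an element that
is good for $A$.
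\end{prop}

\begin{proof}
By Lemma \ref{lem-basic} we have $\xi_A=\sum_{k=1}^qv_k\eta_k$ with
$v_k\in\fraka$ and $\eta_k\in H(A)$.

We first make choices for $k=1,\ldots,q$ in increasing order, starting from
$m_1=0$. Given $m_k$, write $\eta_k=z^{m_k}\eta'_k$, as we may since
$zH(A)=H(A)$. Let $P_k$ be the integer that Lemma \ref{lem-division} provides
for $\eta'_k$, and put $m_{k+1}=\max(m_k,P_k)$.

Next, for $k=q,\ldots,1$ in decreasing order, use Lemma \ref{lem-division} to
choose $\varepsilon_k\in I$ and $\theta_k\in H(A)$ with
\[
\varepsilon_k\theta_k=\eta'_k,\qquad z^{P_k}\theta_k=0,\qquad
\varepsilon_k\theta_l=0\ \text{ for }l>k .
\]
The last condition holds as soon as $\varepsilon_k$ lies in a high enough power
of $I$. For $l<k$ we have $z^{m_k}\theta_l=0$, because $m_k\geq P_l$. Therefore
\[
\Big(\sum_kv_kz^{m_k}\varepsilon_k\Big)\Big(\sum_l\theta_l\Big)
=\sum_kv_k\eta_k=\xi_A ,
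\]
and the first factor is the required element.
\end{proof}

\subsection{Finite covers}

\begin{prop}\label{prop-closed}
Let $\frakb_1,\ldots,\frakb_r$ be ideals of $R$. If each $R/\frakb_i$ has a good
sequence of length $k$, then so does $R/(\frakb_1\cap\cdots\cap\frakb_r)$.
\end{prop}

\begin{proof}
By Remark \ref{rmk-facts}(2), it is the same to ask for one sequence in $I$ that
is good for all $R/\frakb_i$. This settles the case $k=0$.

Let $k=1$. By induction on $r$ we may take $r=2$. Let $z\in I$ be good for
$R/\frakb_2$, let $P$ be as in Corollary \ref{cor-perturb}, and put
$\fraka=(z^P)+\frakb_2$. Then $U_{R/\fraka}$ is affine, and so is its closed
subscheme $U_{R/(\fraka+\frakb_1)}$. Proposition \ref{prop-zeros} gives
$u\in\fraka I$ that is good for $R/\frakb_1$. By Lemma \ref{lem-basic}(3), there
is $N$ such that all elements of $u+I^N$ are good for $R/\frakb_1$. By Corollary
\ref{cor-perturb}, one of them is also good for $R/\frakb_2$.

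Let $k>1$, and let $f_{i,1},\ldots,f_{i,k}\in I$ be good for $R/\frakb_i$. By the
case $k=1$, some $f\in I$ is good for all the rings
$R/(\frakb_i+(f_{i,2},\ldots,f_{i,k}))$. Then each $R/(\frakb_i+(f))$ has a good
sequence of length $k-1$, and we conclude by induction on $k$, applied to
$R/(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-afr}(2)]
The scheme $U_S$ is empty only if $U_R$ is. In view of \eqref{eqn-monotone} it
suffices to show, for all $R\to S$ as in the statement, that $R$ has a good
sequence of length $k$ if $S$ has one. We use induction on $k$. The case $k=0$ is
Chevalley's theorem.

Let $k\geq1$. Adjoining the generators of $S$ one at a time, we may assume that
$S=R[T]/J$, where $J$ contains a monic polynomial $q$. Let $R'$ be a splitting
algebra of $q$, with roots $y_i$, and put
\[
\frakb_i=(g(y_i):g\in J)\subseteq R' .
\]
Every homomorphism from $R$ to an algebraically closed field extends to $S$, and
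the extension sends $T$ to a root of $q$. It follows that every prime of $R'$
contains some $\frakb_i$, so $\bigcap_i\frakb_i$ is nilpotent. Each
$R'/\frakb_i$ is an $S$-algebra, and hence has a good sequence of length $k$. By
Proposition \ref{prop-closed}, $R'$ has a good sequence
$u_1,\ldots,u_k\in IR'$.

Let $f\in R$ be the determinant of multiplication by $u_1$ on the free
$R$-module $R'$. Then $f\in I$, and $f\in u_1R'$ by the Cayley--Hamilton theorem.
Moreover, $f$ lies in a prime of $R$ exactly when $u_1$ is not a unit in the
fiber of $R'$ over that prime. So $R/(f)\to R'/(u_1)$ is finite and surjective on
spectra. The target has a good sequence of length $k-1$. By induction so does
$R/(f)$, and together with $f$ this gives a good sequence of length $k$ for $R$.
\end{proof}

\subsection{Localization and completion}

\begin{lem}\label{lem-patch}
Let $s,t\in R$ be comaximal. If $R_s$ and $R_t$ have good sequences of length
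$k$, then so does $R$.
\end{lem}

\begin{proof}
For $k=0$ this follows from \eqref{eqn-xi}. Let $k\geq1$. After clearing
denominators, both sequences lie in $I$. Let $z_1,z_2$ be their first members,
and let $\frakb_1,\frakb_2\subseteq R$ be the ideals generated by their other
members. Put
\[
A_1=(R/\frakb_1)_s,\qquad A_2=(R/\frakb_2)_t,\qquad
A_0=(R/(\frakb_1\cap\frakb_2))_{st}.
\]
For $i=1,2$ the element $z_i$ is good for $A_i$. It suffices to find $f\in I$
that is good for both $A_1$ and $A_2$. Then $(R/(f))_s$ and $(R/(f))_t$ have good
sequences of length $k-1$, and induction applies.

Let $P$ satisfy Corollary \ref{cor-perturb} for both pairs $(A_i,z_i)$, and put
\[
\fraka=((z_1^P)+\frakb_1)\cap((z_2^P)+\frakb_2).
\]
The scheme $U_{A_0/\fraka A_0}$ is a union of two closed affine subsets, so it is
affine. By Proposition \ref{prop-closed} over $R_{st}$, the ring $A_0$ has a good
element, which we may take in $I$. Proposition \ref{prop-zeros} and Lemma
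\ref{lem-basic} now give $u\in\fraka I$ and $\theta\in H(A_0)$ with
$u\theta=\xi_{A_0}$. By Corollary \ref{cor-perturb} there are
$\varepsilon_1,\varepsilon_2\in I$ that kill $\theta$ and such that
$u+\varepsilon_i$ is good for $A_i$. Consider
\[
F(T)=u+(1-T)\varepsilon_1+T\varepsilon_2\in R[T].
\]
In $H(A_0[T])$ we have $F\theta=\xi_{A_0[T]}$, so $U_{A_0[T]/(F)}$ is affine.

Let $C=A_1[T]/(F)$. This ring is thin, since $A_1$ is. The scheme $U_{C/TC}$ is
affine because $F(0)$ is good for $A_1$. Hence $\xi_C=T\zeta$ for some
$\zeta\in H(C)$. On the other hand, $C_t$ is an algebra over $A_0[T]/(F)$, so
$H(C)_t=0$. Thus $t^M\zeta=0$ for some $M$. For every $\tau\in t^MR$ we get
$\xi_C=(T-\tau)\zeta$, which says that $F(\tau)$ is good for $A_1$.

By symmetry, after enlarging $M$, the element $F(\tau)$ is good for $A_2$
whenever $1-\tau\in s^MR$. Since $s^M$ and $t^M$ are comaximal, some $\tau$
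satisfies both conditions. Take $f=F(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-afr}(3)]
One inequality is \eqref{eqn-monotone}. Suppose that $\afr(I,R_\frakm)\le r$ for
all $\frakm$. If $r=0$ then $I$ is nilpotent, so let $r\geq1$. The set
\[
J=\{s\in R:\afr(I,R_s)\le r\}
\]
contains $0$ and is closed under multiplication by elements of $R$. It is closed
under addition by Lemma \ref{lem-patch}, applied to $R_{s+t}$. By \eqref{eqn-xi},
a sequence in $I$ that is good for $R_\frakm$ is good for $R_s$ for some
$s\notin\frakm$. So the ideal $J$ lies in no maximal ideal, and $1\in J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-afr}(4)]
We show by induction on $r\geq1$ that $\afr(I,R_t)\le r$ and
$\afr(I,R/tR)\le r-1$ imply $\afr(I,R)\le r$. If $r=1$ then $U_R=U_{R_t}$, and
there is nothing to prove.

Let $r=2$. Then $U_{R/tR}$ is affine, and some $x\in I$ is good for $R_t$. By
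Lemma \ref{lem-basic}, the ring $R$ is thin, $tH(R)=H(R)$, and $\xi_R$ becomes
divisible by $x$ in $H(R)_t$. The map $H(R)\to H(R)_t$ is surjective, so
\[
\xi_R=x\theta_1+\eta
\]
with $\theta_1\in H(R)$ and with $\eta$ killed by a power of $t$. Let $P$ be as in
Lemma \ref{lem-division} for $z=t$ and this $\eta$, and write
$\theta_1=t^P\theta_0$. That lemma gives $\varepsilon\in I$ and $\theta$ with
$\varepsilon\theta=\eta$, $t^P\theta=0$ and $\varepsilon\theta_0=0$. Then
\[
(t^Px+\varepsilon)(\theta_0+\theta)=x\theta_1+\eta=\xi_R ,
\]
so $t^Px+\varepsilon$ is good for $R$.

Let $r\geq3$. Take $x_1,\ldots,x_{r-1}\in I$ good for $R_t$, and
$y_1,\ldots,y_{r-2}\in I$ good for $R/tR$. By Lemma \ref{lem-basic}(3), for large
$N$ the element $f=tx_1+y_1^N$ is good for $(R/(x_2,\ldots,x_{r-1}))_t$. Then
$\afr(I,(R/(f))_t)\le r-1$ and $\afr(I,R/(f,t))\le r-2$. By induction
$\afr(I,R/(f))\le r-1$, and so $\afr(I,R)\le r$.
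\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-afr}(5)]
If $I\hat R$ is nilpotent then so is $I$. Otherwise write $\hat R$ as a filtered
colimit of smooth $R$-algebras, using Remark \ref{rmk-facts}(5). A good sequence
for $\hat R$, and the vanishing of the class $\xi$ modulo this sequence, descend
to one of these algebras. That algebra has nonempty closed fiber, since it maps
to $\hat R$. By Remark \ref{rmk-facts}(6) there is an algebra $E=(R[T]/(q))_g$,
with $q$ monic and nonempty closed fiber, such that
$\afr(I,E)\le\afr(I,\hat R)$.

Let $R'$ be a splitting algebra of $q$ with roots $y_i$, and let $\frakn$ be a
maximal ideal of $R'$. It lies over the maximal ideal of $R$, so
$g(y_i)\notin\frakn$ for some $i$. Hence $R'_\frakn$ is an $E$-algebra. Parts (2)
and (3) of the theorem give
\[
\afr(I,R)=\max_\frakn\afr(I,R'_\frakn)\le\afr(I,E)\le\afr(I,\hat R).
\]
The opposite inequality is \eqref{eqn-monotone}.
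\end{proof}

\begin{cor}\label{cor-ara}
Let $R\subseteq S$ be an integral extension, where $S$ need not be Noetherian.
Then
\[
\ara(I,R)\le\ara(I,S)+1\qquad\text{and}\qquad
\ara(I,R)\le\max_\frakm\ara(I,R_\frakm)+1 .
\]
If $R$ is excellent, the local rings in the second inequality may be replaced by
their completions.
\end{cor}

\begin{proof}
Elements of $IS$ that generate it up to radical already do so in a finite
$R$-subalgebra of $S$. All statements now follow from Theorem \ref{thm-afr}.
\end{proof}

\begin{exa}
The summand $1$ cannot be dropped. Let
$R=\{f\in\mathbb{C}[x]:f(0)=f(1)\}$, and let $I$ be the ideal of the point
$x=2$. It is locally principal, and it becomes principal in $\mathbb{C}[x]$. But
no positive power of $x-2$ lies in $R$, so $\ara(I)=2$.\fin
\end{exa}

\section{Arithmetic rank}\label{sec-ara}

\subsection{Unions of sets with few equations}

We fix an integer $c\geq1$.

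\begin{prop}\label{prop-union}
Suppose that $\Var(I)$ is a union of closed subsets of $\Spec(R)$, each of which
is defined by $c$ equations.
\begin{enumerate}
\item If $\dim(R)\le n$, where $n\geq0$, then
\[
\afr(I)\le\varphi(n):=n+1-\lceil n/c\rceil .
\]
\item Let $m\geq1$ and $s\geq0$. If $\afr(I,R_\frakp)\le m$ for all $\frakp$
outside a closed set $\Sigma$ of dimension at most $s$, then
\[
\afr(I)\le\psi(s):=m+c-1+s-\lceil s/c\rceil .
\]
\end{enumerate}
\end{prop}

\begin{proof}
In case (1), put $\Sigma=\Spec(R)$ and $s=n$. In both cases we use induction on
$s$, for all rings at once; the hypothesis on $\Var(I)$ passes to every
$R$-algebra. By Theorem \ref{thm-afr}(3) we may assume that $(R,\frakm)$ is
local. If $I=R$ then $\afr(I)=1$, and both bounds hold. Otherwise there is an
ideal $\frakg=(g_1,\ldots,g_c)\subseteq\frakm$ with
$\Var(\frakg)\subseteq\Var(I)$.

For $j=1,\ldots,c$ in turn, use Remark \ref{rmk-facts}(3) to add to $g_j$ an
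element of $(g_{j+1},\ldots,g_c)$, so that $g_j$ vanishes on a component of
$\Sigma\cap\Var(g_1,\ldots,g_{j-1})$ only if that component lies in
$\Var(\frakg)$. This does not change $\frakg$. Afterwards, each component of
$\Sigma\cap\Var(g_1,\ldots,g_j)$ that does not lie in $\Var(\frakg)$ has
dimension at most $s-j$. Put
\[
A_j=(R/(g_1,\ldots,g_{j-1}))_{g_j}.
\]
Inverting $g_j$ removes $\Var(\frakg)$, and in particular the closed point. So
\begin{equation}\label{eqn-drop}
\dim(\Sigma\cap\Spec(A_j))\le s-j ,
\end{equation}
where a negative bound means that the set is empty. If $l\le c$ and
$\Var(g_1,\ldots,g_l)\subseteq\Var(I)$, then $l$ applications of Theorem
\ref{thm-afr}(4) give
\begin{equation}\label{eqn-recursion}
\afr(I,R)\le\max\big(\{l\}\cup\{\afr(I,A_j)+j-1:1\le j\le l\}\big).
\end{equation}

In case (1) we can take $l=\min(c,n)$. Indeed, if $n<c$, a component of
$\Var(g_1,\ldots,g_n)$ not contained in $\Var(\frakg)$ would be the closed point,
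which is absurd. The function $\varphi$ is non-decreasing and
$l\le\varphi(l)$, so $l\le\varphi(n)$. For $1\le j\le l$, induction and
\eqref{eqn-drop} give
\[
\afr(I,A_j)+j-1\le\varphi(n-j)+j-1=n-\lceil(n-j)/c\rceil\le\varphi(n),
\]
since $j\le c$. Now apply \eqref{eqn-recursion}.

In case (2) take $l=c$, and note that $c\le m+c-1\le\psi(s)$. By
\eqref{eqn-monotone}, the local rings of $A_j$ at points outside $\Sigma$ have
affine rank at most $m$. If $j>s$ these are all its local rings, so
$\afr(I,A_j)+j-1\le m+c-1$ by Theorem \ref{thm-afr}(3). If $j\le s$, induction
gives
\[
\afr(I,A_j)+j-1\le\psi(s-j)+j-1\le\psi(s),
\]
again because $j\le c$. So \eqref{eqn-recursion} completes the proof.
\end{proof}

\subsection{Regular rings}

\begin{lem}\label{lem-cover}
Let $R=\KK[[x_1,\ldots,x_n]]$, and suppose that the minimal primes of $I$ have
height at most $c$. There is a finite map $R\to S$, surjective on spectra, such
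that $\Var(IS)$ is a finite union of closed sets that are each defined by $c$
equations.
\end{lem}

\begin{proof}
It suffices to treat the case where $I$ is prime; in general one takes the tensor
product over $R$ of the algebras obtained from the minimal primes. Let
$d=\dim(R/I)\geq n-c$. By prime avoidance we can change variables so that
$x_1,\ldots,x_d$ is a system of parameters for $R/I$. Then $R/I$ is a finite
extension of the normal domain $B=\KK[[x_1,\ldots,x_d]]$.

Let $\bar B$ be the integral closure of $B$ in a finite normal extension of its
fraction field that contains $R/I$. Let $\sigma_1,\ldots,\sigma_e$ be the maps
$R\to R/I\to\bar B$ obtained by applying the $B$-automorphisms of $\bar B$. Their
images generate a finite $B$-algebra $B'$, which is a complete local domain. Put
\[
S=R\otimes_BB'=B'[[x_{d+1},\ldots,x_n]],\qquad
\frakg_i=(x_j-\sigma_i(x_j):d<j\le n)\subseteq S .
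\]
Then $R\to S$ is finite and surjective on spectra, and $\frakg_i$ has at most $c$
generators. We have $S/\frakg_i=B'$. The induced map $R\to B'$ is $\sigma_i$,
since both are local $\KK$-algebra maps and they agree on the variables. Hence
$IS\subseteq\frakg_i$.

Conversely, a prime of $S$ that contains $I$ gives homomorphisms
$\chi\colon R/I\to\Omega$ and $\chi'\colon B'\to\Omega$ to an algebraically
closed field, and these agree on $B$. Both extend to $\bar B$. By Remark
\ref{rmk-facts}(4) there is $i$ with $\chi(x_j)=\chi'(\sigma_i(x_j))$ for all
$j$. So the prime contains $\frakg_i$, and $\Var(IS)=\bigcup_i\Var(\frakg_i)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm-faltings} and \ref{thm-barth}]
Let $\frakm$ be a maximal ideal of $R$. The completion of $R_\frakm$ is a power
series ring over a field in at most $n$ variables. By flatness, the minimal
primes of the extension of $I$ to it have height at most $c$. Let $S$ be the
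algebra over this completion that is given by Lemma \ref{lem-cover}. Then
$\dim(S)\le n$, and by Theorem \ref{thm-afr}(2) and (5),
\[
\afr(I,R_\frakm)=\afr(I,S).
\]
Proposition \ref{prop-union}(1) bounds this number by
$\varphi(n)=n-\lfloor(n-1)/c\rfloor$. Parts (3) and (1) of Theorem
\ref{thm-afr} now give $\ara(I)\le\varphi(n)+1$, which is Theorem
\ref{thm-faltings}.

In the situation of Theorem \ref{thm-barth}, let $\Sigma\subseteq\Spec(S)$ be the
preimage of the exceptional closed set. Completions and finite maps do not raise
dimension, so $\dim(\Sigma)\le s$. By \eqref{eqn-monotone} and Theorem
\ref{thm-afr}(1), the local rings of $S$ outside $\Sigma$ have affine rank at
most $c$. Proposition \ref{prop-union}(2) with $m=c$ gives
$\afr(I,S)\le2c-1+s-\lceil s/c\rceil$, and we conclude as before.

Finally, the cone over a projective variety of codimension $c$ with isolated
singularities is locally defined by $c$ equations outside a closed set of
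dimension at most one. For $s=1$ the bound equals $2c$.
\end{proof}

\subsection{Examples and open questions}

\begin{exa}\label{exa-sharp}
Divide the variables of $\KK[x_1,\ldots,x_n]$ into $k=\lceil n/c\rceil$ nonempty
blocks of size at most $c$, and let $I$ be the intersection of the ideals
generated by the blocks. Then $U_R$ is a product of $k$ punctured affine spaces,
and the K\"unneth formula gives
\[
\ara(I)\geq\cd(I)=n-k+1=n-\left\lfloor\frac{n-1}{c}\right\rfloor .
\]
The Segre variety $\PP^1\times\PP^c\subseteq\PP^{2c+1}$ is smooth of codimension
$c$, and its ideal has arithmetic rank $2c-1$ by \cite{BS}. So neither the bound
of Theorem \ref{thm-faltings} nor the bound $2c$ can be lowered by more than
one.\fin
\end{exa}

The extra equation enters only through Proposition \ref{prop-two}, and our method
does not remove it.

\begin{prb}
Is the ideal of every smooth projective variety of codimension $c$ generated up
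to radical by $2c-1$ polynomials?\fin
\end{prb}

The elements constructed in Lemmas \ref{lem-three-two} and \ref{lem-division}
are sums of terms of very different degrees, so the proofs say nothing about
homogeneous equations.

\begin{prb}
Is every smooth projective variety of codimension $c$ an intersection of a number
of hypersurfaces that is bounded in terms of $c$?\fin
\end{prb}

A good sequence of minimal length cuts $U_R$ into $\afr(I)$ locally closed affine
pieces.

\begin{prb}
Suppose that $U_R$ has a filtration by closed subsets with $r$ affine successive
differences. Is $\afr(I)\le r$?\fin
\end{prb}

\end{document}
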